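\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\eps}{\varepsilon}

\title[Universal cumulants of the current]{Universal cumulants of the current for gradient exclusion processes on a ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute, up to an error $o(n^{-2})$, the long-time cumulant generating function of the current and the activity for gradient exclusion processes with speed change on a ring of $n$ sites. For asymmetries $o(n^{-1/2})$, the correction to the hydrodynamic value is the universal function predicted by Appert-Rolland, Derrida, Lecomte and van Wijland. For asymmetries of order $n^{-1/2}$ it is again universal, and equals the principal eigenvalue of a tilted stochastic Burgers generator. For simple exclusion the result holds up to the dynamical phase transition. We deduce the asymptotics of every cumulant of the current, and the Gaussian law of the density fluctuations under an atypical current.
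\end{abstract}

\maketitle

\section{Introduction}

Exclusion processes on a ring are the basic test case for the theory of current fluctuations in diffusive systems. One counts the net number $Q_t$ of jumps to the right during a long time $t$. To leading order in the size $n$ of the ring, the macroscopic fluctuation theory \cite{BDGJL} expresses the large deviations of $Q_t$ through two coefficients, the diffusivity $D$ and the mobility $\sigma$. See \cite{BGL} for a rigorous treatment of the weakly asymmetric simple exclusion process. The answer is Gaussian as long as the optimal density profile is flat, which ceases to be the case at a dynamical phase transition \cite{BD}. In particular, the cumulants of order three and higher are invisible at this order.

Appert-Rolland, Derrida, Lecomte and van Wijland \cite{ADLW} predicted that these cumulants are nevertheless universal. Let $\mu_n(\lambda)=\lim_{t\to\infty}t^{-1}\log\E e^{\lambda Q_t/n}$. Their prediction, for an arbitrary diffusive system without external field, is
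\begin{equation}\label{conj}
\lim_{n\to\infty}n^2\Big(\mu_n(\lambda)-\frac{\lambda^2}{2}\mu_n''(0)\Big)=D\,\mc F\Big(\frac{\sigma\sigma''}{16D^2}\lambda^2\Big),
\end{equation}
where
\begin{equation}\label{F}
\mc F(u)=-4\sum_{m\ge1}\Big(\pi m\sqrt{\pi^2m^2-2u}-\pi^2m^2+u\Big),\qquad u<\pi^2/2.
\end{equation}
Near the origin, $\mc F(u)=\sum_{k\ge2}\frac{B_{2k-2}}{(k-1)!\,k!}(-2u)^k$, with $B_k$ the Bernoulli numbers. They derived \eqref{conj} from a formal expansion of fluctuating hydrodynamics and, for simple exclusion, from the Bethe ansatz. Prolhac and Mallick \cite{PM} extended the Bethe ansatz computation to asymmetries of order $1/n$, order by order in $\lambda$, and suggested that the formula persists for all asymmetries $o(n^{-1/2})$. The crossover at $n^{-1/2}$ has been studied in solvable models \cite{DM,BrD}. The closest rigorous work we know is that of Dagallier \cite{Dag}. For simple exclusion with asymmetry of order $1/n$, and in part of the subcritical region, he obtained the static and dynamic fluctuations of the process conditioned on an atypical current, as predicted in \cite{BDLW}. We know of no proof of \eqref{conj} for a class of non-integrable systems.

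Our purpose is to prove \eqref{conj} for all nearest-neighbor gradient exclusion processes with positive local rates that are reversible for the Bernoulli measures. Theorem \ref{thm:main} allows a joint tilt of current and activity, and any asymmetry $O(n^{-1/2})$. It gives the function $\mc F$ in the whole range $o(n^{-1/2})$, and a model-independent crossover function at order $n^{-1/2}$. The tilt is restricted only by a macroscopic inequality, which holds for small tilts, and which for simple exclusion holds exactly up to the phase transition (Theorem \ref{thm:sep}). Non-gradient systems are not treated.

The proof starts from the key estimate in Zhao's work \cite{Zh} on moderate deviations for the weakly asymmetric exclusion process. There, an exponential tilt produces a quadratic term $\sum_x(\eta_x-\rho)(\eta_{x+1}-\rho)\partial H$. It is controlled through the Feynman--Kac formula, by moving one factor along a flow of Jara and Menezes \cite{JM} and applying sub-Gaussian bounds. In \cite{Zh} this term is negligible on a diverging exponential scale. In our problem a term of the same form carries the whole correction, and must be identified up to $o(1)$. We achieve this by combining the flow with the logarithmic Sobolev inequality. The outcome, Proposition \ref{prop:rep}, is a version for quadratic forms of the second order Boltzmann--Gibbs principle of \cite{GJ,GJS}. The second main ingredient is a bound on the energy of the Perron eigenvector, uniform in $n$ (Proposition \ref{prop:energy}).

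We give two applications. Theorem \ref{thm:cum} provides the asymptotics of each cumulant. Theorem \ref{thm:cond} identifies the static fluctuations of the conditioned process, which extends the static result of \cite{Dag} to the whole subcritical region and to gradient models.

Section \ref{sec:model} contains the definitions and statements. The proof of Theorem \ref{thm:main} occupies Sections \ref{sec:rep}--\ref{sec:limit}, and the two applications are derived in Section \ref{sec:app}.

\section{Model and results}\label{sec:model}

Let $\T_n=\Z/n\Z$. Fix $\rho\in(0,1)$ and a sequence $\rho_n\to\rho$ with $n\rho_n\in\Z$. Let $\nu_n$ be the uniform measure on the configurations $\eta\in\{0,1\}^{\T_n}$ with $n\rho_n$ particles. Write $\eta^{x,x+1}$ for $\eta$ with the values at $x$ and $x+1$ exchanged, and
\[\nabla_xf(\eta)=f(\eta^{x,x+1})-f(\eta),\qquad \omega_x=\eta_x-\eta_{x+1},\qquad(\tau_x\eta)_y=\eta_{x+y}.\]
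For a local function $\varphi$ on $\{0,1\}^\Z$, put $\varphi_x=\varphi\circ\tau_x$, viewed as a function on the ring. Let $\tilde\varphi(r)$ be its mean under the Bernoulli product measure of density $r$.

Fix a local function $c>0$ which does not depend on $\eta_0,\eta_1$ and satisfies the gradient condition
\begin{equation}\label{grad}
j:=c\,\omega_0=h_0-h_1\qquad\text{for some local function }h.
\end{equation}
Simple exclusion is the case $c=1$. Another example is $c=1+\theta(\eta_{-1}+\eta_2)$ with $\theta>-1/2$. Given a field $E_n\in\R$, we consider the process with generator $\sum_xc_xe^{E_n\omega_x/n}\nabla_x$. Set
\[a=c\,\omega_0^2,\qquad\chi(r)=r(1-r),\qquad D(r)=\tilde c(r),\qquad\sigma(r)=\tilde a(r)=2\chi(r)D(r).\]
Computing $\sum_xx\operatorname{Cov}(j,\eta_x)$ from both sides of \eqref{grad} gives $\tilde h'=D$. When no argument is shown, $\chi,D,\sigma,\sigma''$ are evaluated at $\rho$.

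Let $Q_t$ be the number of jumps to the right minus the number of jumps to the left up to time $t$, and let $K_t$, the activity, be the total number of jumps. We study
\[\mu_n(\lambda,\kappa)=\lim_{t\to\infty}\frac1t\log\E\exp\Big\{\frac{\lambda}{n}Q_t+\frac{\kappa}{n^2}K_t\Big\}.\]

\subsection{The generating function}

\begin{assumption}\label{ass}
The number $\kappa\in\R$ is fixed, and the real sequences $E_n,\lambda_n$ satisfy
\[\frac{E_n+\lambda_n}{\sqrt n}\to\beta\in\R,\qquad\kappa+\lambda_n\Big(E_n+\frac{\lambda_n}2\Big)\to\gamma\in\R.\]
\end{assumption}

The limit will depend on the model only through $D$ and
\begin{equation}\label{bu}
b=\frac{\beta\sqrt\chi\,\sigma''}{2D},\qquad u=\frac{\gamma\chi\sigma''}{4D}=\frac{\gamma\sigma\sigma''}{8D^2}.
\end{equation}
We call $\gamma$ \emph{admissible} if there is $\vartheta\in(0,1)$ such that
\begin{equation}\label{adm}
\gamma\int_0^1\big(\sigma(w)-\sigma(\rho)\big)\,ds\le\vartheta\,\mc I(w),\qquad\mc I(w):=\int_0^1\frac{D(w)^2(w')^2}{2\sigma(w)}\,ds,
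\end{equation}
for all Lipschitz profiles $w:\R/\Z\to(0,1)$ with mean $\rho$. By the Poincar\'e inequality, all $\gamma$ close to $0$ are admissible. If $\sigma$ is concave, so are all $\gamma\ge0$. Taking $w=\rho+\eps\cos2\pi s$ shows that admissibility implies $u<\pi^2/2$.

We next define the limiting operator. Let $(Y_k)_{k\ge1}$ be independent standard complex Gaussian variables, so that $\E|Y_k|^2=1$, and put $Y_{-k}=\overline{Y_k}$, $Y_0=0$. On polynomials in the $Y_k$, $k\ne0$, let $\partial_k=\partial/\partial Y_k$. Its adjoint for $\langle F,G\rangle=\E[\overline FG]$ is $\partial_k^*=Y_k-\partial_{-k}$. Define
\[\mc L=-\sum_{k\ne0}4\pi^2k^2\partial_k^*\partial_k,\qquad W_k^M=\sum_{0<|m|\le M}\big(Y_mY_{k-m}-\one_{k=0}\big),\qquad\mc A^M=-2\pi i\sum_{k\ne0}kW_k^M\partial_k.\]
Let $H^1$ be the completion of the polynomials for the norm $\|F\|_1^2=\langle F,(1-\mc L)F\rangle$. By Lemma \ref{lem:gauss} below, $W_k^M$ converges as $M\to\infty$ to a bounded form $W_k$ on $H^1$. Hence $\mc A=\lim_M\mc A^M$ and
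\[\mc H_{b,u}=\mc L+b\mc A+2uW_0\]
map polynomials to the dual of $H^1$. Here $\mc L+b\mc A$ is the generator of the stochastic Burgers equation $\partial_tY=\partial_s^2Y-b\,\partial_s(Y^2)+\sqrt2\,\partial_s\xi$ on the circle \cite{GP}, and $W_0$ is the integral of the Wick square of $Y$. The formal adjoint of $\mc H_{b,u}$ is $\mc H_{-b,u}$. We say that $\Lambda\in\R$ is a \emph{principal eigenvalue} of $\mc H_{b,u}$ if there is an almost surely positive $\psi\in H^1$ such that
\begin{equation}\label{weak}
\langle\psi,\mc H_{-b,u}P\rangle=\Lambda\langle\psi,P\rangle\qquad\text{for every polynomial }P.
\end{equation}

Finally, put
\[\gamma_n=n^2\Big(e^{\kappa/n^2}\cosh\frac{E_n+\lambda_n}n-\cosh\frac{E_n}n\Big),\qquad\mathsf a_n=\nu_n\Big(\sum_xa_x\Big).\]
Under Assumption \ref{ass}, $\gamma_n\to\gamma$. We shall see that $\mathsf a_n=n\sigma(\rho_n)-\chi\sigma''/2+o(1)$.

\begin{theorem}\label{thm:main}
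For $b\in\R$ and $u<\pi^2/2$, the operator $\mc H_{b,u}$ has exactly one principal eigenvalue $\Phi(b,u)$. It is even in $b$, and $\Phi(0,u)=\mc F(u)$. If Assumption \ref{ass} holds and $\gamma$ is admissible, then, with $b,u$ as in \eqref{bu},
\begin{equation}\label{main}
\lim_{n\to\infty}\big(n^2\mu_n(\lambda_n,\kappa)-\gamma_n\mathsf a_n\big)=D\,\Phi(b,u).
\end{equation}
\end{theorem}

If $E_n=0$, then $Q_t$ is a martingale by \eqref{grad}, and $n^2\partial_\lambda^2\mu_n(0,0)=\mathsf a_n$. So for $E_n=\kappa=0$ and fixed $\lambda$, formula \eqref{main} is \eqref{conj}. For $b\ne0$, the theorem says that all our models share the crossover function of simple exclusion. We do not derive a closed formula for it.

For general $c$, we claim only that admissibility is sufficient. For simple exclusion it is sharp, the critical point aside.

\begin{theorem}\label{thm:sep}
Let $c=1$, so that $u=-\chi\gamma$. Then $\gamma$ is admissible if and only if $u<\pi^2/2$. If Assumption \ref{ass} holds with $\beta=0$ and $u>\pi^2/2$, then $n^2\mu_n(\lambda_n,\kappa)-\gamma_n\mathsf a_n\to+\infty$.
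\end{theorem}

\subsection{Cumulants and the conditioned process}

The derivative $\partial_\lambda^k\mu_n(0,0)$ is the $k$-th cumulant of $Q_t/n$ per unit time, as $t\to\infty$. For $k\ge2$, let
\[\mc C_k^n=n^2\partial_\lambda^k\mu_n(0,0)-\one_{k=2}\cosh(E_n/n)\,\mathsf a_n.\]

\begin{theorem}\label{thm:cum}
Let $k\ge2$.
\begin{enumerate}
\item If $E_n=E$ is fixed, then
\[\lim_{n\to\infty}\mc C_k^n=D\,\frac{d^k}{d\lambda^k}\Big|_{\lambda=0}\mc F\Big(\frac{\sigma\sigma''}{16D^2}\lambda(\lambda+2E)\Big).\]
In particular, for $E=0$,
\[\lim_{n\to\infty}n^2\partial_\lambda^{2k}\mu_n(0,0)=D\,\frac{(2k)!\,B_{2k-2}}{(k-1)!\,k!}\Big(-\frac{\sigma\sigma''}{8D^2}\Big)^k.\]
\item If $E_n\to\infty$ and $E_n/\sqrt n\to\beta\in[0,\infty)$, then $\Phi(b,\cdot)$ is analytic at $0$ and
\[\lim_{n\to\infty}E_n^{-k}\,\mc C_k^n=D\Big(\frac{\sigma\sigma''}{8D^2}\Big)^k\partial_u^k\Phi(b,0).\]
\end{enumerate}
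\end{theorem}

Weight the trajectories on $[0,t]$ by $\exp\{\lambda_nQ_t/n+\kappa K_t/n^2\}$, and let $\pi_n$ be the limit as $t\to\infty$ of the law of $\eta(t/2)$. This is the stationary state of the conditioned process. With $\bar\eta_x=\eta_x-\rho_n$, $\chi_n=\chi(\rho_n)$ and $e_k(x)=e^{2\pi ikx/n}$, the Fourier modes of the density are
\[Y_k^n=\frac1{\sqrt{n\chi_n}}\sum_{x\in\T_n}e_{-k}(x)\,\bar\eta_x.\]

\begin{theorem}\label{thm:cond}
Let Assumption \ref{ass} hold with $\beta=0$ and $\gamma$ admissible. Under $\pi_n$, the modes $(Y_k^n)_{k\ge1}$ converge in law to independent circular complex Gaussian variables with second moments $(1-2u/(\pi k)^2)^{-1/2}$.
\end{theorem}

\section{Proof of Theorem \ref{thm:main}: replacement estimates}\label{sec:rep}

Throughout, $n$ is large. Constants $C$ may depend on $c$, $\rho$ and on fixed objects such as a set $B$ or a polynomial $P$, but not on $n,\ell,M,\delta$ unless this is indicated.

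\subsection{The tilted generator}

Put
\[S=\sum_xc_x\nabla_x,\qquad A=\sum_xj_x\nabla_x,\qquad V=\sum_xa_x-\mathsf a_n.\]
In $L^2(\nu_n)$, the operator $S$ is symmetric, and $A$ is antisymmetric because $\sum_xj_x=0$. The number $\mu_n(\lambda_n,\kappa)$ is the Perron eigenvalue of
\[f\mapsto\sum_xa_x\Big[e^{\kappa/n^2+(E_n+\lambda_n)\omega_x/n}f(\eta^{x,x+1})-e^{E_n\omega_x/n}f(\eta)\Big].\]
Use $e^{s\omega}=\cosh s+\omega\sinh s$ for $\omega=\pm1$, and again $\sum_xj_x=0$. We find that $n^2\mu_n-\gamma_n\mathsf a_n$ is the Perron eigenvalue $\Lambda_n$ of
\begin{equation}\label{M}
\mc M_n=\alpha_nn^2S+\beta_nn^{3/2}A+\gamma_nV,
\end{equation}
where
\[\alpha_n=e^{\kappa/n^2}\cosh\frac{E_n+\lambda_n}n\to1,\qquad\beta_n=\sqrt n\,e^{\kappa/n^2}\sinh\frac{E_n+\lambda_n}n\to\beta.\]

Let $\|\cdot\|$ be the norm of $L^2(\nu_n)$, and define
\[\mc E(f)=\frac{n^2}2\sum_x\nu_n\big(c_x|\nabla_xf|^2\big),\qquad\|f\|_1^2=\|f\|^2+\mc E(f).\]
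We measure a function $X$ of the configuration by
\[\|X\|_*=\sup\big\{|\nu_n(Xfg)|:\|f\|_1\le1,\ \|g\|_1\le1\big\}.\]

We use two known results. The first is the logarithmic Sobolev inequality for simple exclusion \cite{LY}: for densities bounded away from $0$ and $1$, $\operatorname{Ent}_{\nu_n}(f^2)\le Cn^2\sum_x\|\nabla_xf\|^2$. Since $c>0$, it gives
\begin{equation}\label{lsi}
\operatorname{Ent}_{\nu_n}(f^2)\le C\mc E(f),\qquad\operatorname{Var}_{\nu_n}(f)\le C\mc E(f).
\end{equation}
The second is the central limit theorem for sampling without replacement \cite{Haj}, by which $Y^n\to Y$ under $\nu_n$ in finite-dimensional distributions. All moments converge as well, by the next lemma. Write $\bar\eta_B=\prod_{x\in B}\bar\eta_x$.

\begin{lemma}\label{lem:sub}
Fix a finite nonempty $B\subset\Z$. Let $X=\sum_xg_x\bar\eta_{B+x}$ and $s=\sum_x|g_x|^2>0$. Then $\nu_n(e^{|X|^2/(Cs)})\le2$, and $\|Xf\|^2\le Cs\|f\|_1^2$ for all $f$.
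\end{lemma}

\begin{proof}
Split the range of $x$ into four arcs of almost equal length, and each arc into residue classes modulo $1+\operatorname{diam}B$. Each partial sum depends on at most $n/2$ sites. Under the Bernoulli measure of density $\rho_n$, it is a sum of independent centered terms bounded by $|g_x|$, so Hoeffding's inequality applies. The marginal of $\nu_n$ on at most $n/2$ sites has density at most $C$ with respect to this measure, since the density is a ratio of two binomial probabilities, the numerator being $O(n^{-1/2})$ and the denominator of order $n^{-1/2}$. The first claim follows from the triangle inequality for the sub-Gaussian norm. The second follows from the first, the entropy inequality and \eqref{lsi}, applied to $|f|$.
\end{proof}

\subsection{Flow estimates}

If $F$ does not depend on $\eta_y,\eta_{y+1}$, exchanging these two variables gives
\begin{equation}\label{ibp}
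|\nu_n(F\omega_yfg)|=\tfrac12\big|\nu_n\big(F\omega_y\nabla_y(fg)\big)\big|\le\tfrac12\big(\|Ff\|\|\nabla_yg\|+\|Fg\|\|\nabla_yf\|\big).
\end{equation}
Suppose that each $F_y$ has this property and satisfies $\|F_yf\|^2\le s\|f\|_1^2$ for all $f$. Summing \eqref{ibp} over $y$ and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{flow}
\Big\|\sum_yF_y\omega_y\Big\|_*\le C\sqrt{s/n}.
\end{equation}

Let $\zeta_x=\ell^{-1}\sum_{z=1}^\ell\bar\eta_{x+z}$. Take $B=\{z_1<\dots<z_p\}\subset[-\ell,\ell]$, with $(p+2)\ell<n$. We can write $\bar\eta_{z_i}-\zeta_{i\ell}=\sum_zJ_i(z)\omega_z$, where the flow $J_i$ takes values in $[0,1]$ and is supported in $z_i\le z<(i+1)\ell$. Therefore
\begin{equation}\label{tele}
\bar\eta_{B+x}-\prod_{i=1}^p\zeta_{x+i\ell}=\sum_{i=1}^p\sum_zJ_i(z)\,\omega_{x+z}F_{i,x},\qquad F_{i,x}=\prod_{l<i}\bar\eta_{x+z_l}\prod_{l>i}\zeta_{x+l\ell}.
\end{equation}
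When $J_i(z)\ne0$, the function $F_{i,x}$ does not depend on $\eta_{x+z},\eta_{x+z+1}$.

A local function has a finite expansion $\varphi=\sum_B\hat\varphi_n(B)\bar\eta_B$. Its coefficients are bounded and satisfy $\sum_{|B|=p}\hat\varphi_n(B)=\tilde\varphi^{(p)}(\rho_n)/p!$. For fixed $k\in\Z$, let
\[Z_k^\varphi=\sum_xe_{-k}(x)\sum_{|B|\ge2}\hat\varphi_n(B)\,\bar\eta_{B+x}.\]
Collecting the terms of degree zero and one, we have
\begin{equation}\label{dec}
\sum_xe_{-k}(x)\varphi_x=n\tilde\varphi(\rho_n)\one_{k=0}+\sqrt{n\chi_n}\,\big(\tilde\varphi'(\rho_n)+O(1/n)\big)Y_k^n+Z_k^\varphi,
\end{equation}
where $Y_0^n=0$. We identify a polynomial $P$ with the function $P(Y^n)$. Since $|\nabla_xY_k^n|\le C|k|n^{-3/2}$ and the modes have bounded moments, $\|P\|_1\le C$.

\begin{proposition}\label{prop:rep}
Fix $k\in\Z$, a local function $\varphi$ and a polynomial $P$.
\begin{enumerate}
\item For $B$ and $\ell$ as above, with $p\ge2$,
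\[\Big\|\sum_xe_{-k}(x)\Big(\bar\eta_{B+x}-\prod_{i=1}^p\zeta_{x+i\ell}\Big)\Big\|_*\le C\sqrt{\ell/n}.\]
\item $\|Z_k^\varphi\|_*\le C$.
\item For every $M\ge1$,
\[\limsup_{n\to\infty}\sup_{\|f\|_1\le1}\Big|\nu_n\Big(fP\Big[Z_k^\varphi-\frac{\chi\tilde\varphi''(\rho)}2\big(W_k^M-\one_{k=0}\big)\Big]\Big)\Big|\le\frac C{\sqrt M}.\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By \eqref{tele}, the function is a sum over $i$ of terms $\sum_yF_y\omega_y$, with $F_y=\sum_xe_{-k}(x)J_i(y-x)F_{i,x}$. For $i=p$, Lemma \ref{lem:sub} applied to $B\setminus\{z_p\}$ gives $\|F_yf\|^2\le C\ell\|f\|_1^2$. For $i<p$, we have $|F_y|\le\sum_xJ_i(y-x)|\zeta_{x+p\ell}|$, while $\|\zeta_xf\|^2\le C\ell^{-1}\|f\|_1^2$ by the same lemma. This gives the same bound. Now apply \eqref{flow}.

(2) For $p\ge2$, we have $|\nu_n(fg\prod_i\zeta_{x+i\ell})|\le\|\zeta_{x+\ell}f\|\|\zeta_{x+2\ell}g\|\le C\ell^{-1}\|f\|_1\|g\|_1$. Use (1) with $\ell=\lfloor n/(p+3)\rfloor$.

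(3) For $|B|\ge3$, use (1) with $\ell=\lfloor n^{3/4}\rfloor$. By Lemma \ref{lem:sub}, the $L^4$ norm of $\sum_x\prod_i|\zeta_{x+i\ell}|$ is at most $Cn\ell^{-3/2}\to0$. So these sets do not contribute.

For $|B|=2$, put $\Gamma(z)=\sum_xe_{-k}(x)\bar\eta_x\bar\eta_{x+z}$, and let $d=z_2-z_1$. The term to be studied is $e_k(z_1)\Gamma(d)$. Since $\Gamma(n-d)=e_{-k}(d)\Gamma(d)$, by (2) it equals $\frac12(\Gamma(d)+\Gamma(n-d))$ up to $O(1/n)$ in the norm $\|\cdot\|_*$. For $1\le z\le n-1$, define
\[g(z)=\frac{\one_{z=d}+\one_{z=n-d}}2-\frac2n\sum_{m=1}^M\cos\frac{2\pi mz}n-q,\qquad q=\frac{1+2M/n}{n-1},\]
so that $\sum_{z=1}^{n-1}g(z)=0$. We have the identities
\[\sum_{z\in\T_n}\Gamma(z)=0,\qquad\frac1n\sum_{z\in\T_n}e_{-m}(z)\Gamma(z)=\chi_nY_m^nY_{k-m}^n,\qquad\frac{\Gamma(0)}n=\chi_n\one_{k=0}+O\Big(\frac{|Y_k^n|}{\sqrt n}\Big).\]
They give
\begin{align*}
\sum_{z=1}^{n-1}g(z)\Gamma(z)&=\frac{\Gamma(d)+\Gamma(n-d)}2-\chi_n\sum_{0<|m|\le M}Y_m^nY_{k-m}^n+\Big(\frac{2M}n+q\Big)\Gamma(0)\\
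&=\frac{\Gamma(d)+\Gamma(n-d)}2-\chi\big(W_k^M-\one_{k=0}\big)+o(1),
\end{align*}
where the error tends to zero in $L^4$.

It remains to bound the left side. Let $J(z)=g(1)+\dots+g(z)$. By summation by parts, the left side equals $\sum_yF_y\omega_y$, where
\[F_y=\sum_{z=1}^{n-2}J(z)\,e_{-k}(y-z)\,\bar\eta_{y-z}\]
does not depend on $\eta_y,\eta_{y+1}$. By Lemma \ref{lem:sub} and \eqref{flow}, its norm $\|\cdot\|_*$ is at most $C(n^{-1}\sum_zJ(z)^2)^{1/2}$. For fixed $M$, the flow $J$ is bounded, and for $0<s<1$,
\[J(\lfloor ns\rfloor)\to\frac12-s-\sum_{m\le M}\frac{\sin2\pi ms}{\pi m}=\sum_{m>M}\frac{\sin2\pi ms}{\pi m}.\]
The square of the limit has integral at most $1/M$. Summing over $B$ proves (3).
\end{proof}

Take $f=P=1$, $k=0$ and $\varphi=a$ in (3), and let $M\to\infty$. This gives $\mathsf a_n=n\sigma(\rho_n)-\chi\sigma''/2+o(1)$, and hence
\begin{equation}\label{V}
V=Z_0^a+\chi\sigma''/2+o(1),\qquad\|V\|_*\le C,
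\end{equation}
with a deterministic $o(1)$.

\subsection{The action on polynomials}

A function of the modes is called \emph{invariant} if it is unchanged by the rotations $Y_k\mapsto e^{2\pi iks}Y_k$, $s\in\R$. An invariant polynomial satisfies $\sum_kkY_k\partial_kP=0$.

\begin{lemma}\label{lem:gen}
Let $P$ be a polynomial and $\|f_n\|_1\le1$. Then $\nu_n(f_n[n^2SP-D\mc LP])\to0$, and
\[\limsup_{n\to\infty}\Big|\nu_n\Big(f_n\Big[VP-\frac{\chi\sigma''}2W_0^MP\Big]\Big)\Big|\le\frac C{\sqrt M}.\]
If $P$ is invariant, then also
\[\limsup_{n\to\infty}\Big|\nu_n\Big(f_n\Big[n^{3/2}AP-\frac{\sqrt\chi\,\sigma''}2\mc A^MP\Big]\Big)\Big|\le\frac C{\sqrt M}.\]
\end{lemma}

\begin{proof}
The second claim follows from \eqref{V} and Proposition \ref{prop:rep}(3). For the other two, Taylor's formula gives, with errors tending to zero in $L^2$,
\begin{align*}
n^2SP&=\sum_k\partial_kP\;n^2SY_k^n+\frac12\sum_{k,l}\partial_k\partial_lP\;n^2\sum_xc_x\nabla_xY_k^n\nabla_xY_l^n+o(1),\\
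n^{3/2}AP&=\sum_k\partial_kP\;n^{3/2}AY_k^n+o(1).
\end{align*}
Let $d_k=n(e^{-2\pi ik/n}-1)=-2\pi ik+O(1/n)$. Since $S\eta_x=h_{x-1}-2h_x+h_{x+1}$ and $A\eta_x=a_{x-1}-a_x$,
\[n^2SY_k^n=-\frac{|d_k|^2}{\sqrt{n\chi_n}}\sum_xe_{-k}(x)h_x,\qquad n^{3/2}AY_k^n=\frac{d_k}{\sqrt{\chi_n}}\sum_xe_{-k}(x)a_x.\]
By \eqref{dec}, the identity $\tilde h'=D$ and Proposition \ref{prop:rep}(2), we can replace $n^2SY_k^n$ by $-4\pi^2k^2DY_k^n$. By Lemma \ref{lem:sub},
\[n^2\sum_xc_x\nabla_xY_k^n\nabla_xY_l^n=\frac{d_kd_l}{n\chi_n}\sum_xe_{-k-l}(x)a_x\to8\pi^2k^2D\,\one_{k+l=0}\quad\text{in }L^4.\]
This proves the first claim. Next, \eqref{dec} gives
\[n^{3/2}AP=-2\pi i\sqrt n\,\sigma'(\rho_n)\sum_kkY_k^n\partial_kP+\sum_k\frac{d_k}{\sqrt{\chi_n}}Z_k^a\,\partial_kP+o(1).\]
The first sum vanishes for invariant $P$. Proposition \ref{prop:rep}(3) applies to the second.
\end{proof}

\section{Proof of Theorem \ref{thm:main}: energy bound}\label{sec:energy}

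For small $\gamma$, the following estimate is immediate from \eqref{V}. The point is that it holds for every admissible $\gamma$, with an error of order one rather than $o(n)$. The proof uses the IMS localization formula (see \cite{Si}) and an inequality of Hoffmann-Ostenhof type \cite{HO}.

\begin{proposition}\label{prop:energy}
If $\gamma$ is admissible, there are $\eps>0$ and $C<\infty$ such that, for all large $n$ and all real $f$,
\[\gamma\,\nu_n(Vf^2)\le(1-\eps)\mc E(f)+C\|f\|^2.\]
\end{proposition}

\begin{proof}
Fix a small $\delta>0$, and put $\ell=\lfloor\delta n\rfloor$, $M=\lceil\delta^{-3}\rceil$, $t=\delta^{1/4}$. We take $n$ large depending on $\delta$.

\textbf{Step 1.} We first localize the low modes. Let $X\in\R^{2M}$ list the real and imaginary parts of $Y_1^n,\dots,Y_M^n$. Take $\xi\in C_c^\infty((-1,1)^{2M})$ with $\int\xi^2=1$, and put $\xi_y=\xi(X-y)$. Then $\int\xi_y^2\,dy=1$, and
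\[\int\big(\nabla_x(f\xi_y)\big)^2dy=(\nabla_xf)^2+f(\eta)f(\eta^{x,x+1})\int(\nabla_x\xi_y)^2dy.\]
The last integral is at most $C_\delta n^{-3}$. So $\int\mc E(f\xi_y)\,dy\le\mc E(f)+C_\delta\|f\|^2$, and it is enough to prove the proposition for the functions $f\xi_y$.

We may thus assume that $\|f\|=1$, and that each $Y_m^n$ with $|m|\le M$ oscillates by at most $3$ on the support of $f$. Write $\mc E=\mc E(f)$. Since $|V|\le Cn$, we may also assume $\mc E\le Cn$. Let $\bE$ denote expectation under $f^2\nu_n$, and put
\[r_x=\bE\eta_x,\qquad\Theta=\sqrt{\mc E/n},\qquad\theta=\sqrt{(\delta\mc E+M^2)/n}.\]
We shall use
\begin{equation}\label{theta}
\theta\le C\sqrt\delta,\qquad n\theta(\theta+\Theta)\le C\sqrt\delta\,\mc E+C_\delta.
\end{equation}

\textbf{Step 2.} We show that $f^2\nu_n$ is close to local equilibrium with profile $r$. By \eqref{ibp}, $|r_x-r_{x+1}|\le\|\nabla_xf\|$. Hence $|r_x-r_y|\le C\sqrt{|x-y|\,\mc E}/n$. As the $r_x$ have average $\rho_n$, also $|r_x-\rho_n|\le C\Theta$.

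In Fourier variables,
\[\zeta_x=\sqrt{\chi_n/n}\sum_{-n/2<m\le n/2}p_me_m(x)Y_m^n,\qquad|p_m|\le\min\{1,(\delta|m|)^{-1}\}.\]
The modes $|m|\le M$ contribute an oscillation of at most $CM/\sqrt n$ on the support of $f$. The other modes add up to $\sum_yg_y\bar\eta_y$, with $\sum_y|g_y|^2\le2/(n\delta^2M)\le2\delta/n$. By Lemma \ref{lem:sub}, the variance of $\zeta_x$ under $\bE$ is therefore at most $C\theta^2$. Together with the bound on $|r_x-r_y|$, this gives, for each fixed $i$,
\begin{equation}\label{conc}
\bE\big(\zeta_{x+i\ell}-(r_x-\rho_n)\big)^2\le C\theta^2.
\end{equation}
By \eqref{ibp} and $|F_{i,x}|\le1$, the expectation of \eqref{tele} is at most $C\sqrt{\ell\mc E}/n\le C\theta$ in absolute value. With \eqref{conc} we get $\bE\bar\eta_{B+x}=(r_x-\rho_n)^{|B|}+O(\theta)$. Consequently,
\begin{equation}\label{loceq}
\bE h_x=\tilde h(r_x)+O(\theta),\qquad\bE a_x=\sigma(r_x)+O(\theta).
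\end{equation}

For $p\ge2$, \eqref{conc} gives the finer bound $\bE\prod_{i\le p}\zeta_{x+i\ell}=(r_x-\rho_n)^p+O(\theta(\theta+\Theta))$. Let $\hat\sigma(r,s)=\sigma(r+s)-\sigma(r)-\sigma'(r)s$. By \eqref{V}, Proposition \ref{prop:rep}(1) and \eqref{theta},
\begin{equation}\label{EV}
\Big|\bE V-\sum_x\hat\sigma(\rho_n,r_x-\rho_n)\Big|\le C\sqrt\delta\,\mc E+C_\delta.
\end{equation}

\textbf{Step 3.} We bound $\mc E$ from below. By \eqref{grad}, $\bE h_x-\bE h_{x+1}=-\frac12\nu_n(j_x\nabla_xf^2)$. The Cauchy--Schwarz inequality yields
\begin{equation}\label{HO}
(\bE h_x-\bE h_{x+1})^2\le\bE a_x\cdot\nu_n\big(c_x(\nabla_xf)^2\big).
\end{equation}
Interpolate the values $\bE h_x$ linearly between the points $x/n$, truncate the result to $[\tilde h(0),\tilde h(1)]$, and apply $\tilde h^{-1}$. This defines a Lipschitz function $w:\R/\Z\to[0,1]$. By \eqref{loceq}, on the interval $[x/n,(x+1)/n]$ we have $|w-r_x|\le C\theta$ and $\bE a_x\le\sigma(w)+C\theta$. Summing \eqref{HO} over $x$ and using $\sigma=2\chi D$, we obtain
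\begin{equation}\label{lower}
\mc E\ge n\int_0^1\frac{D(w)(w')^2}{4(\chi(w)+C\theta)}\,ds.
\end{equation}

\textbf{Step 4.} We modify $w$ so that \eqref{adm} applies. Its mean $\bar w$ satisfies $|\bar w-\rho_n|\le C\theta$. Put
\[w^*=\rho+(1-t)(w-\bar w)=(1-t)w+t\rho+(1-t)(\rho-\bar w),\]
which has mean $\rho$. Since $\chi$ is concave and $|\rho-\bar w|\le C\sqrt\delta$, for small $\delta$ we have
\[\chi(w^*)\ge(1-t)\chi(w)+t\chi(\rho)/2\ge(1-t)\big(\chi(w)+C\theta\big),\]
with $C$ as in \eqref{lower}. In particular, $0<w^*<1$. Also $|w^*-w|\le Ct$, so $D(w^*)\le(1+Ct)D(w)$. Thus \eqref{lower} gives $n\mc I(w^*)\le(1+Ct)\mc E$.

On $[x/n,(x+1)/n]$ we have $|(w^*-\rho)-(r_x-\rho_n)|\le C(\theta+t\Theta)$. The function $\hat\sigma(r,s)$ is $s^2$ times a polynomial, and $\int\hat\sigma(\rho,w^*-\rho)=\int(\sigma(w^*)-\sigma(\rho))$. Hence
\[\Big|\sum_x\hat\sigma(\rho_n,r_x-\rho_n)-n\int_0^1\big(\sigma(w^*)-\sigma(\rho)\big)ds\Big|\le Cn(\theta+t\Theta)(\theta+\Theta)+C|\rho_n-\rho|\,\mc E.\]
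By \eqref{theta}, the right side is at most $Ct\mc E+C_\delta$. Combining this with \eqref{EV} and \eqref{adm},
\[\gamma\,\bE V\le\vartheta n\mc I(w^*)+Ct\mc E+C_\delta\le(\vartheta+Ct)\mc E+C_\delta.\]
It remains to choose $\delta$ with $\vartheta+Ct<1$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}: passage to the limit}\label{sec:limit}

\subsection{The limiting operator}

In this subsection, norms refer to the Gaussian space. The chaos decomposition of $\mc A$ is taken from \cite{GP}. Truncation in the degree, used here to prove uniqueness, goes back to \cite{LaY}; see \cite{GPP} for the Burgers generator. We include the short proofs.

\begin{lemma}\label{lem:gauss}
For $M'>M\ge1$, $|\langle F,(W_k^{M'}-W_k^M)G\rangle|\le CM^{-1/2}\|F\|_1\|G\|_1$. Moreover, $\mc A=\mc A_+-\mc A_+^*$, where $\mc A_+$ raises the order of the Wiener chaos by one. For $F$ of order $p$ and $G$ of order $p+1$,
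\begin{equation}\label{graded}
|\langle G,\mc A_+F\rangle|\le C\sqrt p\,\|G\|_1\|F\|_1.
\end{equation}
\end{lemma}

\begin{proof}
By density we can work with polynomials. Gaussian integration by parts gives
\[\E\big[(Y_mY_{k-m}-\one_{k=0})\overline FG\big]=\E\big[Y_{k-m}\partial_{-m}(\overline FG)\big].\]
Since $Y_l=\partial_l^*+\partial_{-l}$, we have $\|Y_lF\|\le C\|F\|_1$ uniformly in $l$. Also $\sum_{|m|>M}\|\partial_mF\|\le CM^{-1/2}\|F\|_1$. The first claim follows. This also shows that each $W_k^M$ is a bounded form on $H^1$.

Normal ordering gives
\[\mc A=-2\pi i\sum_{l,m}(l+m)\big(\partial_l^*\partial_m^*+2\partial_l^*\partial_{-m}+\partial_{-l}\partial_{-m}\big)\partial_{l+m},\]
where $l,m,l+m\ne0$. Call the first part $\mc A_+$. After symmetrizing the indices, the second part is $-\mc A_+^*$ and the third vanishes. Finally,
\[|\langle G,\mc A_+F\rangle|\le2\pi\Big(\sum_{l,m}l^2\|\partial_m\partial_lG\|^2\Big)^{1/2}\Big(\sum_{l,m}\frac{(l+m)^2}{l^2}\|\partial_{l+m}F\|^2\Big)^{1/2},\]
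and $\sum_m\|\partial_m\partial_lG\|^2=p\|\partial_lG\|^2$.
\end{proof}

Let $\mathfrak h(F,G)=\langle F,\mc H_{0,u}G\rangle$. It extends to a bounded symmetric form on $H^1$.

\begin{lemma}\label{lem:uniq}
The operator $\mc H_{b,u}$ has at most one principal eigenvalue, and $\mc H_{-b,u}$ has the same one.
\end{lemma}

\begin{proof}
The map $Y\mapsto-Y$ exchanges $\mc H_{b,u}$ and $\mc H_{-b,u}$. So it suffices to show that $\Lambda=\Lambda'$ whenever $(\Lambda,\psi)$ solves \eqref{weak} and $(\Lambda',\phi)$ solves it with $-b$ in place of $b$, with $\psi,\phi>0$. Let $\psi_p,\phi_p$ be the chaos components, and let $\Pi_p$ be the projection on orders at most $p$. By Lemma \ref{lem:gauss} and density, we can test the first equation with $\Pi_p\phi$ and the second with $\Pi_p\psi$. Subtracting, and using $\mc A=\mc A_+-\mc A_+^*$,
\[(\Lambda-\Lambda')\langle\psi,\Pi_p\phi\rangle=\mathfrak h(\psi,\Pi_p\phi)-\mathfrak h(\phi,\Pi_p\psi)-b\big(\langle\psi_{p+1},\mc A_+\phi_p\rangle+\langle\phi_{p+1},\mc A_+\psi_p\rangle\big).\]
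The difference of the two $\mathfrak h$ terms tends to zero as $p\to\infty$. By \eqref{graded}, the last term is at most $\sqrt p$ times a summable sequence, so it tends to zero along a subsequence. Thus $(\Lambda-\Lambda')\langle\psi,\phi\rangle=0$, and $\langle\psi,\phi\rangle>0$.
\end{proof}

\begin{lemma}\label{lem:explicit}
For $u<\pi^2/2$, $\mc F(u)$ is a principal eigenvalue of $\mc H_{0,u}$. It has a normalized eigenfunction $\Psi$ such that, under the density $\Psi^2$, the modes have the Gaussian law of Theorem \ref{thm:cond}. There is $g>0$ such that, for real $F\in H^1$,
\begin{equation}\label{gap}
\mathfrak h(F,F)\le\mc F(u)\|F\|^2-g\big(\|F\|^2-\langle F,\Psi\rangle^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $R_m=|Y_m|^2$ and $\theta_m=\frac12(1-\sqrt{1-2u/(\pi m)^2})$. Let $\Psi_M$ be the normalized multiple of $\exp\sum_{m\le M}\theta_mR_m$. On functions of $R_m$, the operator $\mc L$ acts as $8\pi^2m^2(R\partial_R^2+(1-R)\partial_R)$. Since $8\pi^2m^2(\theta_m-\theta_m^2)=4u$,
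\[(\mc L+2uW_0^M)\Psi_M=\sum_{m\le M}(8\pi^2m^2\theta_m-4u)\,\Psi_M.\]
The eigenvalue is the $M$-th partial sum of \eqref{F}. As $\theta_m<1/2$ and $\sum_mm^2\theta_m^2<\infty$, the products $\Psi_M$ converge in $H^1$ to a positive function $\Psi$. By Lemma \ref{lem:gauss}, it solves \eqref{weak} with $\Lambda=\mc F(u)$. Under $\Psi_M^2$, the modes are independent Gaussians, and $\E|Y_m|^2=(1-2\theta_m)^{-1}$ for $m\le M$. These variances are uniformly bounded. The ground state transform $F\mapsto F/\Psi_M$ and the Gaussian Poincar\'e inequality give \eqref{gap} for the truncated operator, with $g$ independent of $M$. Let $M\to\infty$.
\end{proof}

\subsection{Convergence of the eigenvalue}

Let $G$ be a real, bounded, continuous and invariant function of finitely many modes. The case $G\ne0$ is needed only in Section \ref{sec:app}. Let $\Lambda_n(G)$ be the Perron eigenvalue of $\mc M_n+G(Y^n)$.

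\begin{proposition}\label{prop:limit}
Let $(\alpha_n,\beta_n,\gamma_n)$ in \eqref{M} be any real sequence converging to $(1,\beta,\gamma)$, with $\gamma$ admissible. Then $\Lambda_n(G)$ is bounded. For each of its limit points $\Lambda$, there is an almost surely positive $\psi\in H^1$ such that
\begin{equation}\label{weakG}
\langle\psi,(D\mc H_{-b,u}+G)P\rangle=\Lambda\langle\psi,P\rangle\qquad\text{for every polynomial }P.
\end{equation}
\end{proposition}

\begin{proof}
Let $\psi_n>0$ be the Perron eigenvector with $\|\psi_n\|=1$. Being unique, it is translation invariant. By the antisymmetry of $A$, Proposition \ref{prop:energy} and \eqref{V},
\begin{equation}\label{up}
\Lambda_n(G)=-\alpha_n\mc E(\psi_n)+\nu_n\big((\gamma_nV+G)\psi_n^2\big)\le-\tfrac\eps2\mc E(\psi_n)+C.
\end{equation}
The operator $L=\alpha_nn^2S+\beta_nn^{3/2}A$ is a Markov generator preserving $\nu_n$, with rates at least $n^2c_x/2$. Divide the eigenvalue equation by $\psi_n$ and integrate. Let $z_x=\nabla_x\log\psi_n$, which changes sign under the exchange of $x$ and $x+1$. Since $\nu_n(V)=\nu_n(L\log\psi_n)=0$,
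\begin{equation}\label{low}
\Lambda_n(G)-\nu_n(G)\ge\frac{n^2}2\sum_x\nu_n\big(c_x(e^{z_x}-1-z_x)\big)\ge\frac12\mc E(\log\psi_n).
\end{equation}
Hence $\Lambda_n(G)$, $\mc E(\psi_n)$ and $\mc E(\log\psi_n)$ are bounded.

By \eqref{lsi}, the functions $\psi_n^2$ are uniformly integrable and the variance of $\log\psi_n$ is bounded. The first fact and $\|\psi_n\|=1$ imply that $\nu_n(1/2\le\psi_n\le K)\ge1/K$ for some constant $K$. So the mean of $\log\psi_n$ is bounded too, and $\log\psi_n$ is tight. Pass to a subsequence along which $\Lambda_n(G)\to\Lambda$ and $(\psi_n,Y^n)$ converges in law to $(X,Y)$, with $0<X<\infty$. Put $\psi=\E[X\mid Y]$. This function is positive, square integrable and invariant. By uniform integrability,
\[\nu_n\big(\psi_nF(Y^n)\big)\to\langle\psi,F\rangle\]
for every continuous $F$ of finitely many modes and of polynomial growth.

For a real polynomial $P$, Lemma \ref{lem:gen} gives $\mc E(P)\to-D\langle P,\mc LP\rangle$, and
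\[D|\langle\psi,\mc LP\rangle|=\lim|\nu_n(\psi_n\,n^2SP)|\le C\lim\mc E(P)^{1/2}\le C\|P\|_1,\]
where the last norm is the Gaussian one. Since $\mc L$ has an orthonormal basis of polynomial eigenfunctions, this shows that $\psi\in H^1$.

Now let $P$ be invariant. The eigenvalue equation implies
\[\nu_n\big(\psi_n(\alpha_nn^2S-\beta_nn^{3/2}A+\gamma_nV+G)P\big)=\Lambda_n(G)\,\nu_n(\psi_nP).\]
Apply Lemma \ref{lem:gen}, let $n\to\infty$, and then let $M\to\infty$ using Lemma \ref{lem:gauss}. In view of \eqref{bu}, the limit is \eqref{weakG}. If $P$ is a monomial which is not invariant, both sides of \eqref{weakG} vanish, because $\psi$ is invariant and the operator commutes with rotations.
\end{proof}

\subsection{Simple exclusion}

\begin{lemma}\label{lem:sharp}
For every Lipschitz $w:\R/\Z\to(0,1)$ with mean $\rho$,
\[\int_0^1\frac{(w')^2}{\chi(w)}\,ds\ge\frac{4\pi^2}{\chi(\rho)}\int_0^1(w-\rho)^2\,ds.\]
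\end{lemma}

\begin{proof}
Since $\sqrt\chi$ is concave, $\sqrt{\chi(w)}\le\sqrt{\chi(\rho)}\,v$, where $v=1+q(w-\rho)$ and $q=\chi'(\rho)/(2\chi(\rho))$. If $q=0$, the claim follows from Wirtinger's inequality. Otherwise, it is enough to show that
\begin{equation}\label{v}
\int(v'/v)^2\ge4\pi^2\Big(\int v^2-1\Big)
\end{equation}
for positive periodic $v$ with mean one. Let $v_-$ and $v_+$ be the minimum and maximum of $v$. Every level between them is crossed at least twice. By the inequality of arithmetic and geometric means,
\[\int\Big[(v'/v)^2+4\pi^2(v_+-v)(v-v_-)\Big]\ge8\pi\int_{v_-}^{v_+}\frac{\sqrt{(v_+-y)(y-v_-)}}y\,dy=4\pi^2\big(\sqrt{v_+}-\sqrt{v_-}\big)^2.\]
As $\int(v_+-v)(v-v_-)=v_++v_--v_+v_--\int v^2$, the left side of \eqref{v} is at least $4\pi^2(\int v^2+v_+v_--2\sqrt{v_+v_-})$. Finally, $v_+v_--2\sqrt{v_+v_-}\ge-1$.
\end{proof}

For $c=1$, the left side of \eqref{adm} equals $(2u/\chi)\int(w-\rho)^2$. By Lemma \ref{lem:sharp}, $\mc I(w)\ge(\pi^2/\chi)\int(w-\rho)^2$. So $\gamma$ is admissible whenever $u<\pi^2/2$. The converse was noted in Section \ref{sec:model}.

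\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:limit} with $G=0$, the sequence $\Lambda_n/D$ is bounded and each of its limit points is a principal eigenvalue of $\mc H_{b,u}$. By Lemma \ref{lem:uniq}, it converges to the unique one. With $c=1$, every pair $(b,u)$ with $u<\pi^2/2$ arises from some $\beta$ and some admissible $\gamma$. So $\Phi(b,u)$ exists for all these pairs. It is even in $b$ by Lemma \ref{lem:uniq}, and $\Phi(0,u)=\mc F(u)$ by Lemma \ref{lem:explicit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sep}]
Only the divergence remains to be shown. By the Feynman--Kac formula and H\"older's inequality, the Perron eigenvalue of \eqref{M} is a convex function of the coefficient of $V$, for fixed $\alpha_n,\beta_n$. As just proved, it converges to $\mc F(u')$ when this coefficient is $-u'/\chi$ with $u'<\pi^2/2$. Hence, for $u_1<u_2<\pi^2/2<u$,
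\[\liminf_{n\to\infty}\Lambda_n\ge\mc F(u_2)+(u-u_2)\frac{\mc F(u_2)-\mc F(u_1)}{u_2-u_1}.\]
Let $u_1\uparrow u_2$ and then $u_2\uparrow\pi^2/2$. By \eqref{F}, $\mc F(u_2)$ stays bounded and $\mc F'(u_2)\to+\infty$.
\end{proof}

\section{Proof of Theorems \ref{thm:cum} and \ref{thm:cond}}\label{sec:app}

\subsection{A sector condition}

To differentiate \eqref{main}, we need to take $\lambda$ complex. This requires a bound on $A$, which we obtain by adapting Varadhan's decomposition into cycles \cite{Var}.

\begin{lemma}\label{lem:sector}
For translation invariant $f$ and $g$, $|\nu_n(g\,nAf)|\le C\mc E(f)^{1/2}\mc E(g)^{1/2}$.
\end{lemma}

\begin{proof}
Let $h$ depend only on the sites $-r,\dots,r$, and let $I=\{-r,\dots,r+1\}$. Define $R\eta$ by $(R\eta)_{y+1}=\eta_y$ for $|y|\le r$ and $(R\eta)_{-r}=\eta_{r+1}$, leaving the other sites unchanged. Then $h_1\circ R=h_0$. Write
\[j\nabla_0f=Uf+2h\,(f\circ R-f).\]
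If $g'$ is symmetric under permutations of $I$, changes of variables give $\nu_n(g'Uf)=-2\nu_n(g'f(j+h_1-h_0))=0$. So we may subtract from $g$ its symmetrization over $I$. Each permutation of $I$ is a product of a bounded number of adjacent exchanges, and $\|\nabla_xf\|$, $\|\nabla_xg\|$ do not depend on $x$. Therefore
\[|\nu_n(gUf)|\le C\|\nabla_0g\|\|\nabla_0f\|.\]

The map $T=\tau_1\circ R$ fixes the sites $-r,\dots,r$ and rotates the others cyclically. It preserves $\nu_n$ and $h$, has order at most $n$, and $f\circ T=f\circ R$, $g\circ T=g\circ R$. Let $\hat g$ be the average of $g$ over the powers of $T$. Then $\nu_n(\hat gh(f\circ T-f))=0$ and $\|g-\hat g\|\le n\|g\circ T-g\|$. Hence
\[\big|\nu_n\big(gh(f\circ R-f)\big)\big|\le Cn\|\nabla_0g\|\|\nabla_0f\|.\]
Finally, $\nu_n(g\,nAf)=n^2\nu_n(gj\nabla_0f)$ and $n^3\|\nabla_0f\|^2\le C\mc E(f)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cum}}

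Take $\kappa=0$. Put $\lambda_n=z$ in case (1), and $\lambda_n=z/E_n$ in case (2). The coefficients of \eqref{M} are entire functions of $z$. For $|z|\le1$ and large $n$,
\[\operatorname{Re}\alpha_n\ge\tfrac12,\qquad\sqrt n\,|\operatorname{Im}\beta_n|+|\gamma_n|\le C|z|.\]
Let $\Pi$ be the orthogonal projection on translation invariant functions of mean zero. The number $\nu_n(\bar fAf)$ is purely imaginary. So by Lemma \ref{lem:sector}, \eqref{V} and \eqref{lsi}, there is $\eps_0>0$, independent of $n$, such that
\[\operatorname{Re}\nu_n\big(\bar f(\Lambda-\mc M_n)f\big)\ge\eps_0\|f\|_1^2\qquad\text{whenever }f=\Pi f\text{ and }|z|,|\Lambda|\le\eps_0.\]
Thus $\Pi(\Lambda-\mc M_n)\Pi$ is invertible on the range of $\Pi$. Since $|\nu_n(Vf)|\le C\|f\|_1$, the holomorphic function
\[\mc T_n(z,\Lambda)=\gamma_n^2\,\nu_n\big(V\,[\Pi(\Lambda-\mc M_n)\Pi]^{-1}V\big)\]
is bounded by $C|z|^2$. By Rouch\'e's theorem, for $z$ in a disc independent of $n$, the equation $\Lambda=\mc T_n(z,\Lambda)$ has exactly one solution with $|\Lambda|<\eps_0$. This solution is holomorphic in $z$.

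For small real $z$, the Perron eigenvalue satisfies $0\le\Lambda_n\le C|z|$, by \eqref{low}, the equality in \eqref{up}, and \eqref{V}. Normalize its eigenvector as $1+f$ with $f=\Pi f$. The eigenvalue equation then reads $\Pi(\Lambda_n-\mc M_n)f=\gamma_nV$ and $\Lambda_n=\gamma_n\nu_n(Vf)$. So $\Lambda_n$ is the solution above.

The functions $\Lambda_n(z)$ are therefore holomorphic and uniformly bounded on a fixed disc. For small real $z$ they converge by Theorem \ref{thm:main}, with $\gamma=z(E+z/2)$ in case (1) and $\gamma=z$ in case (2). By Vitali's theorem, the limit is holomorphic and all derivatives at $0$ converge. In particular, the case $c=1$ shows that $\Phi(b,\cdot)$ is analytic at $0$ for every $b$. It remains to recall that $n^2\mu_n=\gamma_n\mathsf a_n+\Lambda_n$. The $k$-th derivative of $\gamma_n\mathsf a_n$ in $\lambda$ at $0$ equals $\cosh(E_n/n)\mathsf a_n$ for $k=2$, and is $O((1+|E_n|)/n)$ for $k\ge3$.\qed

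\subsection{Proof of Theorem \ref{thm:cond}}

The density of $\pi_n$ with respect to $\nu_n$ is the normalized product of the left and right Perron eigenvectors of $\mc M_n$. Let $G$ be as in Proposition \ref{prop:limit}. The function $s\mapsto\Lambda_n(sG)$ is convex, and its derivative at $0$ is $\pi_n(G)$. Hence
\begin{equation}\label{convex}
s\,\pi_n(G)\le\Lambda_n(sG)-\Lambda_n(0),\qquad s\in\R.
\end{equation}
Let $\Lambda$ be a limit point of $\Lambda_n(sG)$, and let $\psi$ be given by Proposition \ref{prop:limit}, with $\|\psi\|=1$. Since $b=0$, equation \eqref{weakG} extends by density to $P=\psi$. Put $y^2=1-\langle\psi,\Psi\rangle^2$. By \eqref{gap},
\[\Lambda=D\mathfrak h(\psi,\psi)+s\E[G\psi^2]\le D\mc F(u)-Dgy^2+s\E[G\Psi^2]+C|sy|\le D\mc F(u)+s\E[G\Psi^2]+Cs^2.\]
Insert this in \eqref{convex}, and let $s\to0$ from both sides. We get $\pi_n(G)\to\E[G\Psi^2]$.

Finally, let $G$ be any continuous compactly supported function of finitely many modes. As $\pi_n$ is translation invariant, $\pi_n(G)$ is unchanged when $G$ is averaged over the rotations by multiples of $1/n$. This average converges uniformly to the average over all rotations, which is invariant. Since $\Psi$ is invariant too, $\pi_n(G)\to\E[G\Psi^2]$ also in this case. Lemma \ref{lem:explicit} identifies the limit law.\qed

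\end{document}
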